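\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigprob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
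\newcommand{\cT}{\mathcal{T}}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}

\title{From scalar-flat K\"ahler cones to singular cscK varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a K\"ahler cone of complex dimension $n\geq 3$ with smooth link is a conical singularity of a polarized projective variety of constant scalar curvature if and only if it is scalar-flat. Every such cone is also a bubbling limit of non-collapsed cscK metrics on projective orbifolds of fixed topology, and on a fixed projective manifold if the cone is regular. Unlike in the K\"ahler--Einstein case, the tangent cone is not determined by the singularity: we construct a threefold with one singular point and two cscK metrics whose tangent cones have different volumes.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $(Y,\om_Y)$ be a K\"ahler cone of complex dimension $n\geq 3$ with smooth compact link. The metric $\om_Y$ is scalar-flat exactly when the link is a Sasaki manifold of constant positive transversal scalar curvature, suitably normalized \cite{BG}. The basic example is the cone over a polarized manifold with a constant scalar curvature K\"ahler (cscK) metric of positive scalar curvature. There are many others. Legendre \cite{Le} found affine toric threefolds carrying several scalar-flat cone metrics. Apostolov--Lahdili--Pan \cite{ALP} showed that, for any polarized manifold $D$ with an extremal metric, the cone over $D\times\PP^k$ is scalar-flat for all large $k$.

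\smallskip
A main reason to study these cones, put forward in \cite{ALP}, is the expectation that they appear as bubbling limits of singular cscK metrics and model their singularities. The corresponding picture for K\"ahler--Einstein metrics is well understood. Non-collapsed polarized limits are log terminal varieties with Ricci-flat tangent cones \cite{DS1,DS2}. In the Fano case the tangent cone depends only on the germ of the singularity, as conjectured by Donaldson--Sun \cite{DS2} and proved by Li--Wang--Xu \cite{LWX}. Hein--Sun \cite{HS} obtained the first compact Ricci-flat spaces with non-orbifold isolated conical singularities. For cscK surfaces with bounded Sobolev constants and curvature energy, the limits are orbifolds \cite{TV,ZZ}, so only flat cones occur.

To our knowledge, no compact cscK variety was known with a conical singularity that is not Ricci-flat. The existence theory of \cite{PTT,BJT,PT} concerns log terminal varieties, whereas a $\Q$-Gorenstein scalar-flat cone is always Ricci-flat (Remark~\ref{r:gor}). The gluing theorem of Arezzo--Spotti \cite{AS} deals with Calabi--Yau cones and takes the singular cscK metric as given. This leaves the following question.

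\begin{bigprob}\label{prob}
Which K\"ahler cones occur as singularities of compact cscK varieties, and as bubbling limits of cscK metrics? Is the cone determined by the singularity?
\end{bigprob}

We answer Problem~\ref{prob} for cones with smooth link. A metric is called \emph{conical} at a point if it converges to a cone metric at a polynomial rate, with all derivatives (Definition~\ref{d:conical}). Rescaling shows that the tangent cone of a conical cscK metric is scalar-flat. Our main result says that there is no other restriction.

\begin{bigthm}\label{thm:A}
Let $(Y,\om_Y)$ be a scalar-flat K\"ahler cone of dimension $n\geq3$ with smooth link. Then there is a normal polarized variety, smooth away from one point $x$, with a cscK metric in the class of the polarization which is conical at $x$ with tangent cone $(Y,\om_Y)$.

More precisely, let $(X,L)$ be a normal polarized variety of dimension $n$, smooth away from $x_1,\dots,x_m$. Suppose that each germ $(X,x_j)$ is isomorphic to the vertex of a scalar-flat cone $(Y_j,\om_{Y_j})$. Then there are a blow-up $\pi:\tilde X\to X$ at finitely many other points, an ample $\Q$-line bundle $\tilde L=\pi^*L-\sum a_iE_i$, and a cscK metric in $2\pi c_1(\tilde L)$ which is conical at each $x_j$ with tangent cone $(Y_j,\om_{Y_j})$.
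\end{bigthm}

No stability assumption is made on $(X,L)$, and the Reeb fields may be irregular. Together with Legendre's cones, Theorem~\ref{thm:A} shows that the cscK analogue of the Donaldson--Sun conjecture is false. It fails even on a single variety.

\begin{bigthm}\label{thm:B}
There is a normal projective threefold with exactly one singular point, isomorphic to the vertex of the cone over $(\PP^1\times\PP^1,\cO(6,1))$, which carries two conical cscK metrics whose tangent cones have volume densities $343/486$ and $25/36$.
\end{bigthm}

The next result confirms the expectation of \cite{ALP} for every scalar-flat cone with smooth link.

\begin{bigthm}\label{thm:C}
Let $(Y,\om_Y)$ be as in Theorem~\ref{thm:A}. There are a normal projective variety $\tilde X$, smooth away from a point $x$, a cscK metric $\om_\infty$ on $\tilde X$ which is conical at $x$ with tangent cone $(Y,\om_Y)$, and projective cscK orbifolds $(\tilde X_k,\tilde\om_k)$ with the following properties.
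\begin{enumerate}
\item[(i)] The $\tilde X_k$ are modifications of $\tilde X$ over $x$, of a fixed diffeomorphism type. The metrics $\tilde\om_k$ have the same scalar curvature, and $\Vol B(y,s)\geq \kappa_0s^{2n}$ for all $y\in \tilde X_k$ and $s\leq1$, with $\kappa_0>0$ independent of $k$.
\item[(ii)] $(\tilde X_k,\tilde\om_k)\to(\tilde X,\om_\infty)$ in the Gromov--Hausdorff sense, and smoothly away from $x$.
\item[(iii)] For some $\vep_k\to0$, the metrics $\vep_k^{-2}\tilde\om_k$ converge to a complete scalar-flat K\"ahler orbifold asymptotic to $(Y,\om_Y)$. If $\vep_k\ll\lambda_k\ll1$, then $\lambda_k^{-2}\tilde\om_k$ converges to $\om_Y$.
\end{enumerate}
If the Reeb field of $\om_Y$ is regular, then all the $\tilde X_k$ can be taken equal to one projective manifold, and the classes $[\tilde \om_k]$ converge.
\end{bigthm}

In particular, a non-collapsed limit of cscK metrics on a fixed projective threefold can have a singularity that is neither rational nor Cohen--Macaulay (Corollary~\ref{c:examples}). The K\"ahler classes in Theorems~\ref{thm:B} and~\ref{thm:C} are real classes. We do not decide whether the same degenerations occur in flat families with a fixed Hilbert polynomial.

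\smallskip
The idea of gaining existence by blowing up is not new. It goes back to work of Taubes and of LeBrun--Singer, and to a question attributed to Donaldson; see the account in \cite{SD}. There, Sj\"ostr\"om Dyrefelt proves that every projective variety has a smooth birational model with a cscK metric. His proof uses coercivity of the K-energy after resolving the singularities, so it gives no conical metrics. Our local building block is the blow-up construction of Arezzo--Pacard \cite{AP}, in the form given in \cite[Chapter~8]{Sz}. The passage from many small blow-ups to a density resembles the homogenization of perforated domains \cite{CM}.

\smallskip
We now describe the proof. To keep a prescribed tangent cone, one must solve the cscK equation with potentials that are $o(r^2)$ at the vertex. In this range the linearized operator has a cokernel. It depends on the indicial roots of the cone, about which we know very little when the cone is not Ricci-flat. Our method does not require computing it.

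We start from any metric $\om$ which equals the cone metric near the singular points, and choose a constant $c<\inf\Scal(\om)$. Then $\om$ solves
\[
(\Scal(\om)-c)\,\om^{[n]}=\rho
\]
for a \emph{positive} density $\rho$. Variations of $\rho$ away from the singular points span the cokernel, whatever it is. Hence this equation remains solvable, up to such a variation, after any weakly small change of the right-hand side (Section~\ref{s:density}). A small blow-up removes a definite amount of total scalar curvature (Section~\ref{s:local}). A fine net of blow-ups can therefore absorb $\rho$, and the Schauder fixed point theorem makes the cancellation exact (Section~\ref{s:construction}). The variations of $\rho$ are realized in one of two ways. Moving the points keeps the class rational, and gives Theorem~\ref{thm:A}. Changing the sizes of the blow-ups keeps the variety fixed, and gives Theorems~\ref{thm:B} and~\ref{thm:C}.

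\section{K\"ahler cones and conical metrics}\label{s:cones}

Throughout, $n\geq3$. We write $dd^c=2i\partial\bar\partial$, $\om^{[k]}=\om^k/k!$ and $\om_\phi=\om+dd^c\phi$. The Riemannian scalar curvature and the Laplacian are given by
\[
\Scal(\om)\,\om^{[n]}=2\Ric(\om)\wedge\om^{[n-1]},\qquad (\Delta u)\,\om^{[n]}=dd^cu\wedge\om^{[n-1]}.
\]

\subsection{Conical metrics}
A K\"ahler cone $(Y,\om_Y=\frac14dd^cr^2)$ is always assumed to have a smooth, compact, connected link $\{r=1\}$. With its vertex $o$ included, $Y$ is a normal affine variety \cite{vC}. The Reeb field $\xi=Jr\partial_r$ generates a compact torus, whose complexification acts on $Y$. The function $\log r$ is plurisubharmonic (psh).

\begin{defn}\label{d:conical}
Let $x$ be a point of a normal variety $X$. A K\"ahler metric on a punctured neighbourhood of $x$ is \emph{conical at $x$, with tangent cone $(Y,\om_Y)$}, if under some isomorphism $(X,x)\cong(Y,o)$ it equals $\om_Y+dd^c\phi$, where $|\nabla^k\phi|=O(r^{\delta-k})$ for some $\delta>2$ and all $k\geq0$.
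\end{defn}

Such a metric has a continuous potential near $x$. The following standard lemma lets us pass between conical and smooth K\"ahler metrics within a class; compare \cite[Proposition~2.4]{AS}.

\begin{lem}\label{l:interp}
Let $\psi,\psi'$ be continuous on $\{r\leq 2\}\subset Y$, and smooth and strictly psh away from $o$. Then there is a function with the same properties which equals $\psi$ near $\{r=2\}$ and equals $\psi'$, up to a constant, near $o$.
\end{lem}

\begin{proof}
Let $\theta$ be a cut-off function supported in $\{r<2\}$ and equal to $1$ on $\{r\le1\}$. For small $\vep>0$, the function $\psi+\vep\theta\log r$ is strictly psh away from $o$ and tends to $-\infty$ at $o$. Take its regularized maximum with $\psi'-A$, for $A$ large.
\end{proof}

\begin{rmk}\label{r:gor}
Suppose that $Y$ is $\Q$-Gorenstein and scalar-flat. A homogeneous pluricanonical form gives a harmonic Ricci potential $F+a\log r$, where $F$ is a function on the link. Integrating over the link gives $a=0$. Then $F$ is constant, so $\om_Y$ is Ricci-flat.
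\end{rmk}

\subsection{A partial resolution with positive scalar curvature}
This subsection is needed only for Theorem~\ref{thm:C}. For any K\"ahler cone, define a function $\sigma$ on the link by $\Scal(\om_Y)=4r^{-2}(\sigma-n(n-1))$. For a convex increasing function $f$ of $s=\log r^2$, put $\mu=f'(s)$ and define the \emph{profile} $\Theta$ by $\Theta(\mu)=f''(s)$. The Calabi ansatz \cite{HwS} gives
\begin{equation}\label{e:calabi}
\Scal\big(\tfrac14dd^cf\big)=4\left(\frac{\sigma}{\mu}-\frac{(\mu^{n-1}\Theta)''}{\mu^{n-1}}\right).
\end{equation}
If $\xi$ generates a circle action, there is a weighted blow-up $Z\to Y$ of the vertex. It is an orbifold line bundle over $(Y\setminus o)/\C^*$, and is smooth if $\xi$ is regular. The metric $\frac14dd^cf$ extends to an orbifold K\"ahler metric on $Z$ if $\Theta(1)=0$, $\Theta>0$ on $(1,\infty)$, and $\Theta'(1)=\beta$, where $2\pi/\beta$ is the period of $\xi$.

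\begin{lem}\label{l:psc}
Let $(Y,\om_Y)$ be scalar-flat. There are a weighted blow-up $Z\to Y$ and an orbifold K\"ahler metric $\om_Z$ with $\Scal(\om_Z)>0$ such that, outside a compact set,
\begin{equation}\label{e:AC}
\om_Z=\om_Y+dd^c\psi,\qquad |\nabla^k\psi|=O(r^{1-k})\quad\text{for all }k\ge 0.
\end{equation}
If $\xi$ is regular, there is also a scalar-flat metric satisfying \eqref{e:AC} on the manifold $Z$ defined by $\xi$.
\end{lem}

\begin{proof}
For the last assertion take $\mu^{n-1}\Theta=\mu^n+A\mu+B$, with $A,B$ determined by the conditions at $\mu=1$. This convex function is positive for $\mu>1$, and \eqref{e:calabi} vanishes. After scaling, $f=r^2+O(r^{4-2n})$ up to a constant. These are the metrics of \cite{HwS}.

In general, let $\mathfrak t$ be the Lie algebra of the torus generated by $\xi$. Each $\zeta\in\mathfrak t$ near $\xi$ is the Reeb field of a cone metric $\frac14dd^cr_\zeta^2$ with $\{r_\zeta=1\}=\{r=1\}$, depending smoothly on $\zeta$ \cite{BG}. Choose $\zeta_0$ generating a circle action, so close to $\xi$ that $\sigma_\zeta>\frac12n(n-1)$ for all $\zeta$ on the segment $[\zeta_0,\xi]$. For these $\zeta$, the metric $\frac14dd^cr_\zeta$ has profile $\mu/2$ and positive scalar curvature.

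Let $\zeta(\cdot)$ be a smooth path in this segment, equal to $\zeta_0$ on $(-\infty,0]$ and to $\xi$ on $[1,\infty)$. For $\Lambda>0$ define $R:Y\setminus o\to\R_{>0}$ by
\[
r\Big(\exp\Big(J\int_0^{\log R(y)}\zeta(s/\Lambda)\,ds\Big)\cdot y\Big)=1 .
\]
This determines a smooth function, because $-J\zeta(\log r)$ has a positive lower bound. Near the level set $\{R=e^{s_0}\}$, pull back by the automorphism $\exp(-J\int_0^{s_0}\zeta(s/\Lambda)ds)$. Then $e^{-s_0}R-r_{\zeta(s_0/\Lambda)}$ tends to zero smoothly as $\Lambda\to\infty$, uniformly in $s_0$. So for large $\Lambda$ the form $\frac14dd^cR$ is K\"ahler and has positive scalar curvature. After composing with an element of the complex torus, $R=r$ near infinity, and near $o$ the function $R$ is a translate of $r_{\zeta_0}$. It remains to modify the two ends.

Near infinity, replace the profile $\mu/2$ by $\Theta=\mu-\mu^{1-n}H(\mu)$. Here $H=\mu^n/2$ up to some large value of $\mu$, $0<H''\leq\frac12n(n-1)\mu^{n-2}$ everywhere, and $H''=\mu^{n-3}$ eventually. Then $\Theta\geq\mu/2$, and the scalar curvature is $4\mu^{1-n}H''>0$. Since $\Theta=\mu+O(1)$, the potential is a multiple of $r^2+O(\log r)$, with the corresponding bounds on derivatives.

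Near $o$, let $Z$ be defined by $\zeta_0$, and consider the profile $\mu^{n-1}\Theta=\frac12\mu^n+A\mu+B$ that closes up at $\mu=1$. It gives a metric on $Z$ with scalar curvature $4\mu^{-1}(\sigma_{\zeta_0}-\frac12n(n-1))>0$. Up to a constant, its potential is a multiple of $r_{\zeta_0}+O(r_{\zeta_0}^{2-n})$. Cutting off the error term far out keeps the scalar curvature positive. After scaling and a torus translation, this metric replaces $\frac14dd^cR$ near $o$. A final scaling gives \eqref{e:AC}.
\end{proof}

\section{The scalar curvature equation with a density}\label{s:density}

\subsection{Setup}
We treat two situations together.
\begin{enumerate}
\item[(X)] $M=X\setminus\{x_1,\dots,x_m\}$ with $X$ as in Theorem~\ref{thm:A}. The metric $\om\in2\pi c_1(L)$ equals $\om_{Y_j}$ near each $x_j$; it exists by Lemma~\ref{l:interp}. We fix $c<\inf\Scal(\om)$ and $\delta\in(2,3)$.
\item[(Z)] $M=Z$, and $\om=\om_Z$ is the metric of positive scalar curvature from Lemma~\ref{l:psc}. We put $c=0$ and fix $\delta\in(1,3/2)$.
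\end{enumerate}
Let $M^\circ$ be the smooth locus of $M$. Extend the radial functions to a smooth positive function $r$ on $M$. In both cases $r^{\delta-2}$ is bounded, and
\[
\rho:=(\Scal(\om)-c)\,\om^{[n]}
\]
is a smooth, everywhere positive volume form.

Fix $p>2n$, and put $\alpha=1-2n/p$ and $p'=p/(p-1)$. The weighted Sobolev norms are
\[
\|u\|^p_{W^{k,p}_\nu}=\sum_{j\leq k}\int_M|r^{j-\nu}\nabla^ju|^p\,r^{-2n}\om^{[n]},
\]
and $W^{-k,p}_\nu$ is the dual of $W^{k,p'}_{-2n-\nu}$. We identify functions and top degree forms using $\om^{[n]}$, and set
\[
\cE=W^{3,p}_\delta,\qquad\cF=W^{-1,p}_{\delta-4}.
\]
Then $\rho\in L^p_{\delta-4}\subset\cF$. Elements of $\cE$ are locally $C^{2,\alpha}$, and $|\nabla^2\phi|\leq Cr^{\delta-2}\|\phi\|_\cE$. We use a norm of negative order on $\cF$ because our error terms will be bounded and rapidly oscillating, but not pointwise small.

With $F_\phi=\log(\om_\phi^n/\om^n)$, we have
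\begin{equation}\label{e:div}
\Scal(\om_\phi)\,\om_\phi^{[n]}=2\Ric(\om)\wedge\om_\phi^{[n-1]}-d\big(d^cF_\phi\wedge\om_\phi^{[n-1]}\big).
\end{equation}
Since $W^{1,p}_{\delta-2}$ is a Banach algebra and $|\Ric(\om)|\le Cr^{-2}$, this formula makes $\phi\mapsto(\Scal(\om_\phi)-c)\om_\phi^{[n]}$ a smooth map from a neighbourhood of $0\in\cE$ to $\cF$. Its derivative at $0$ is the formally self-adjoint elliptic operator
\begin{equation}\label{e:L}
\LL\phi=-(\Delta^2\phi)\,\om^{[n]}+\big(2\Ric(\om)\wedge\om^{[n-2]}-c\,\om^{[n-1]}\big)\wedge dd^c\phi .
\end{equation}

\begin{lem}\label{l:reg}
Let $\om$ be a smooth K\"ahler metric on a ball $B$, and let $B'\Subset B$. Suppose that $u\in W^{3,p}(B)$ is small in $C^{2,\alpha}$, and that $f=\Scal(\om_u)-\Scal(\om)$, defined by \eqref{e:div}, satisfies $\|f\|_{C^{k,\alpha}}\leq1$. Then
\[
\|u\|_{C^{k+4,\alpha}(B')}\leq C\big(\|u\|_{C^{2,\alpha}(B)}+\|f\|_{C^{k,\alpha}(B)}\big).
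\]
\end{lem}

\begin{proof}
By \eqref{e:div}, the function $F_u\in W^{1,p}$ is a weak solution of a linear elliptic equation with $C^{0,\alpha}$ coefficients and right-hand side. As $\om_u^{n-1}$ is closed, this equation is in both divergence and non-divergence form. Solving the Dirichlet problem classically, and using uniqueness of weak solutions, gives $F_u\in C^{2,\alpha}$ with the Schauder estimate. Now differentiate $\om_u^n=e^{F_u}\om^n$ and apply the Schauder estimates twice to bound $u$ in $C^{4,\alpha}$. Iterate for $k>0$.
\end{proof}

\subsection{Removing the cokernel}
On the ends of $M$, the operator $r^4\LL$ is asymptotic to a dilation invariant elliptic operator. By Lockhart--McOwen \cite{LM}, $\LL:W^{4,p'}_\nu\to L^{p'}_{\nu-4}$ is Fredholm for $\nu$ outside a discrete set. We choose $\delta$ so that $\nu=4-2n-\delta$ avoids this set. By duality, $\LL:L^p_\delta\to W^{-4,p}_{\delta-4}$ is Fredholm. If $u\in L^p_\delta$ and $\LL u\in\cF$, then $u\in\cE$ by interior estimates on rescaled annuli. Hence
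\begin{equation}\label{e:fred}
\LL:\cE\to\cF\ \text{ is Fredholm, and its image is the annihilator of }\ \ker\LL\cap W^{4,p'}_{4-2n-\delta}.
\end{equation}

Consider families $(c_t,\rho_t)$, with $t\in\R^d$, of one of the following two types.
\begin{enumerate}
\item[(I)] $c_t=c$ and $\rho_t=\rho+\sum_at_a\nu_a$, where the $\nu_a$ are smooth top degree forms.
\item[(II)] (Only in case (X).) $c_t=c+t_1$ and $\rho_t=(\Phi_t)_*\rho$, where $\Phi_t$ is the time one flow of $\sum_{a\geq2}t_aV_a$ and the $V_a$ are smooth vector fields.
\end{enumerate}
In both types, the $\nu_a$ or $V_a$ are supported in a compact set $K_0\subset M^\circ$. Put
\[
\cP(\phi,t)=(\Scal(\om_\phi)-c_t)\,\om_\phi^{[n]}-\rho_t .
\]
This is a smooth map from a neighbourhood of $0\in\cE\times\R^d$ to $\cF$, and $\cP(0,0)=0$.

\begin{lem}\label{l:onto}
There is a family of type \textup{(I)}, and in case \textup{(X)} also one of type \textup{(II)}, for which $d\cP_{(0,0)}$ has a bounded right inverse.
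\end{lem}

\begin{proof}
By \eqref{e:fred}, it suffices to show that the available $t$-derivatives span a dense subspace of $\cF$. Finitely many of them then span a complement of the image of $\LL$.

For type (I), smooth forms with compact support in $M^\circ$ are dense in $L^p_{\delta-4}$, hence in $\cF$. For type (II), the derivatives are $-\om^{[n]}$ and the Lie derivatives $\mathcal L_V\rho$. Suppose that $u\in\cF^*$ annihilates all of them. Then $\int(Vu)\rho=0$ for every compactly supported $V$. Since $\rho>0$ and $M$ is connected, $u$ is constant. Finally $\int u\,\om^{[n]}=0$ gives $u=0$.
\end{proof}

The implicit function theorem now gives the following.

\begin{cor}\label{c:G}
There are $\tau,C_0>0$ and a continuous map $G:\{f\in\cF:\|f\|\leq\tau\}\to\cE\times\R^d$ such that $\cP(G(f))=f$ and $\|G(f)\|\leq C_0\|f\|$.
\end{cor}

We take $\tau$ so small that every $(\phi,t)$ in the image of $G$ satisfies $\frac12\om\leq\om_\phi\leq2\om$ and $\rho_t>0$ on $K_0$. In type (II) we also require $\Phi_t$ to move points by much less than the Lebesgue number of a fixed finite cover of $K_0$ by holomorphic charts.

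\section{Blowing up a point with an arbitrary background}\label{s:local}

Let $\om_0=\frac14dd^c|z|^2$, and let $B_s\subset\C^n$ be the ball of radius $s$. Write $\pi:\widehat\C^n\to\C^n$ for the blow-up of the origin, $E$ for its exceptional divisor, and $\widehat B_s=\pi^{-1}(B_s)$. Let $\eta$ be the scalar-flat Burns--Simanca metric on $\widehat\C^n$, scaled so that lines in $E$ have area $2\pi$. We use two known facts \cite{AP}, \cite[Chapter~8]{Sz}.
\begin{itemize}
\item Away from $E$ we have $\eta=\om_0+dd^c\psi$. Near $E$, the function $\psi-\log|w|$ is smooth. At infinity,
\[
\psi(w)=-\gamma|w|^{4-2n}+O(|w|^{3-2n}),\qquad\gamma>0,
\]
with the corresponding bounds on derivatives.
\item For $\nu\in(4-2n,0)$, the linearization of $\Scal$ at $\eta$ is an isomorphism $C^{4,\alpha}_\nu\to C^{0,\alpha}_{\nu-4}$ of weighted H\"older spaces on $\widehat\C^n$. Here the weight $\nu$ means growth $O(|w|^\nu)$.
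\end{itemize}
Fix a cut-off function $\theta$, equal to $1$ on $B_1$ and supported in $B_2$. Let $b_0$ be the restriction of $\Delta^2(-\gamma\theta|z|^{4-2n})$ to $z\neq0$. It is smooth and supported in $B_2\setminus B_1$. As a distribution, $\Delta^2|z|^{4-2n}$ is a positive multiple of the Dirac mass. Therefore
\[
\kappa:=\int b_0\,\om_0^{[n]}>0 .
\]

\begin{lem}\label{l:local}
There are $\tau_0,C>0$ with the following property. Let $0<\vep\leq\tau_0$. Let $u\in C^{4,\alpha}(\overline B_3)$ have vanishing $2$-jet at $0$ and norm $\|u\|\leq\tau_0$, and put $\om'=\om_0+dd^cu$. Then there is a K\"ahler metric $\tilde\om$ of class $C^{2,\alpha}$ on $\widehat B_3$ such that:
\begin{enumerate}
\item[(i)] $\tilde\om=\om'+dd^cv$ away from $E$, where $v$ is supported in $B_2$ and $v-\vep^2\log|z|$ is $C^{4,\alpha}$ near $E$;
\item[(ii)] $\Scal(\tilde\om)=\Scal(\om')\circ\pi-b$, where $b$ is supported in $B_2\setminus B_1$ and
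\[
\|b-\vep^{2n-2}b_0\|_{C^{0,\alpha}}\leq C\vep^{2n-2}(\|u\|+\vep).
\]
\end{enumerate}
Moreover, $b\in C^0$ depends continuously on $(\vep,u)$, for the $C^4$ topology on $u$.
\end{lem}

\begin{proof}
Multiply $u$ by a fixed cut-off function supported in $B_3$ and equal to $1$ on $B_2$. Put $U(w)=\vep^{-2}u(\vep w)$, viewed as a function on $\widehat\C^n$. Since $u$ vanishes to third order at $0$ and $U$ is supported in $\{|w|\leq3/\vep\}$,
\[
\|U\|_{C^{4,\alpha}_3}\leq C\vep\|u\|,\qquad\|U\|_{C^{4,\alpha}_2}\leq C\|u\| .
\]
Consider the error
\[
e=\Scal(\eta+dd^cU)-\Scal(\om_0+dd^cU)\circ\pi .
\]
On a fixed compact set, both terms are $O(\vep\|u\|)$ in $C^{0,\alpha}$. For large $|w|$, write $S(\cdot)=\Scal(\om_0+dd^c\,\cdot)$. Then $e$ is the second difference $S(\psi+U)-S(\psi)-S(U)+S(0)$. On an annulus $|w|\sim R$ rescaled to unit size, the potentials $\psi$ and $U$ have $C^{4,\alpha}$ norms $O(R^{2-2n})$ and $O(\vep\|u\|R)$. The second difference is bounded by the product of these norms, and scaling back contributes a factor $R^{-2}$. Hence
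\[
\|e\|_{C^{0,\alpha}_{1-2n}}\leq C\vep\|u\| .
\]

The map $(U,V)\mapsto\Scal(\eta+dd^c(U+V))-\Scal(\eta+dd^cU)$ is smooth from a neighbourhood of $0$ in $C^{4,\alpha}_2\times C^{4,\alpha}_{5-2n}$ to $C^{0,\alpha}_{1-2n}$, and vanishes for $V=0$. Its $V$-derivative at $0$ is invertible, since $4-2n<5-2n<0$. So there is a unique small $V$ with
\[
\Scal(\eta+dd^c(U+V))=\Scal(\om_0+dd^cU)\circ\pi,\qquad\|V\|_{C^{4,\alpha}_{5-2n}}\leq C\vep\|u\| .
\]

Set $v(z)=\theta(z)\,\vep^2(\psi+V)(z/\vep)$. On $\widehat B_1$ we have $\tilde\om=\vep^2(\eta+dd^c(U+V))$, so $b=0$ there. On $B_3\setminus B_{1/2}$ we have, in $C^{4,\alpha}$,
\[
v=-\vep^{2n-2}\gamma\theta|z|^{4-2n}+O\big(\vep^{2n-2}(\|u\|+\vep)\big).
\]
The linearization of $\Scal$ at $\om_0$ is $-\Delta^2$. So on this region $b=\Delta^2v+O((\|u\|+\|v\|)\|v\|)$, which proves (ii).

Finally, let $(\vep_j,u_j)\to(\vep,u)$ with $\vep>0$. By Arzel\`a--Ascoli, the $V_j$ subconverge locally in $C^4$ to a solution of the limiting equation with the same bound. By uniqueness this solution is $V$, which gives continuity.
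\end{proof}

\section{Construction of singular cscK varieties}\label{s:construction}

\subsection{Replacing the density by blow-ups}
Keep the notation of Corollary~\ref{c:G}. Choose a smooth function $0\leq\chi\leq1$, with compact support in $M^\circ$ and equal to $1$ on $K_0$, such that
\begin{equation}\label{e:chi}
\|(1-\chi)\rho\|_\cF\leq\tau/2 .
\end{equation}
This is possible because $\rho\in L^p_{\delta-4}$. Let $K\subset M^\circ$ be any compact set containing the support of $\chi$, and let $K'\subset M^\circ$ be a compact neighbourhood of $K$. Distances are measured with any fixed smooth metric on $M^\circ$.

\begin{prop}\label{p:main}
There is $h_0>0$ with the following property. Let $h<h_0$, and let $\{q_i\}$ be a maximal $h$-separated subset of $K$. Then there are $(\phi,t)$ in the image of $G$, points $p_i\in K$, numbers $a_i>0$, and a K\"ahler metric $\tilde\om$ of constant scalar curvature $c_t$ on the blow-up of $M$ at the $p_i$, such that
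\[
\tilde\om=\om_\phi\ \text{ outside }K',\qquad[\tilde\om]=\pi^*[\om]-2\pi\textstyle\sum_i a_i[E_i].
\]
In type \textup{(I)}, $p_i=q_i$. In type \textup{(II)}, all the $a_i$ are rational. On the ends of $M$ we have $|\nabla^k\phi|=O(r^{\delta-k})$ for all $k$.
\end{prop}

\begin{proof}
\emph{Step 1: the points and the sizes.}
There are $O(h^{-2n})$ points $q_i$. Choose a Borel partition of $K$ into sets $Q_i\subset B(q_i,h)$. In type (I), put $p_i(t)=q_i$ and define $a_i(t)>0$ by
\[
\kappa\,a_i(t)^{n-1}=\int_{Q_i}\chi\rho_t+h^{2n+1}.
\]
In type (II), put $p_i(t)=\Phi_t(q_i)$, and choose rational numbers $a_i>0$, independent of $t$, with
\[
0<\kappa\,a_i^{n-1}-\int_{Q_i}\chi\rho\leq h^{2n+1}.
\]
Note that $(\Phi_t)_*(\chi\rho)=\chi\rho_t$, since $\chi=1$ on $K_0$. In both types $a_i^{n-1}\leq Ch^{2n}$, the points $p_i$ are at mutual distance at least $h/C$, and
\begin{equation}\label{e:weak}
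\sum_i\kappa\,a_i^{n-1}\delta_{p_i}-\chi\rho_t\rightharpoonup0\qquad\text{as }h\to0,
\end{equation}
in the sense of measures and uniformly in $t$. For each $i$, choose a holomorphic chart from a fixed finite collection, containing a ball of fixed radius about $p_i(t)$ for all $t$ under consideration. Fix a potential for $\om$ in each of these charts.

\smallskip
\emph{Step 2: a fixed point problem.}
For a constant $A$ to be chosen, let $\cK$ be the set of continuous top degree forms $g$, supported in $K'$, with
\[
\|g\|_{C^0}+h^\alpha[g]_{C^{0,\alpha}}\leq A,\qquad\|g\|_\cF\leq\tau/2 .
\]
This is a non-empty compact convex subset of $C^0$. For $g\in\cK$, put $(\phi,t)=G(g-(1-\chi)\rho)$, which is defined by \eqref{e:chi}. Since $\rho_t-(1-\chi)\rho=\chi\rho_t$, we have
\begin{equation}\label{e:g}
(\Scal(\om_\phi)-c_t)\,\om_\phi^{[n]}=\chi\rho_t+g .
\end{equation}
The $C^{2,\alpha}$ norm of $\phi$ near $K'$ is bounded independently of $A$ and $h$.

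Centre the $i$-th chart at $p_i(t)$. Apply the positive Hermitian linear map that makes $\om_\phi$ standard at that point, and divide the coordinates by $\lambda h$. Here $\lambda>0$ is a small constant, chosen so that the resulting coordinate balls $B_5$ are disjoint and lie in $K'$. In these coordinates
\[
(\lambda h)^{-2}\om_\phi=\om_0+dd^cu_i,
\]
where $u_i$ is obtained from the rescaled local potential by removing its Taylor polynomial of degree two. We have $\|u_i\|_{C^{2,\alpha}(B_5)}\leq Ch^\alpha$. By \eqref{e:g}, the scalar curvature of $\om_0+dd^cu_i$ is at most $C(1+A)h^2$ in $C^{0,\alpha}(B_5)$. Lemma~\ref{l:reg} gives
\begin{equation}\label{e:ui}
\|u_i\|_{C^{4,\alpha}(\overline B_3)}\leq C(h^\alpha+Ah^2).
\end{equation}

Define $\vep_i$ by $(\lambda h\vep_i)^2=a_i$, so that $\vep_i^{2n-2}\leq Ch^2$. For $h$ small, depending on $A$, Lemma~\ref{l:local} applies to $(\vep_i,u_i)$ in every ball. Scaling back, we obtain a K\"ahler metric $\tilde\om$ on the blow-up of $M$ at the points $p_i(t)$. It lies in the stated class, equals $\om_\phi$ outside the balls, and satisfies
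\begin{equation}\label{e:tilde}
\Scal(\tilde\om)=\Scal(\om_\phi)\circ\pi-\sum_ib_i .
\end{equation}
Here $b_i$ is $(\lambda h)^{-2}$ times the function $b$ of Lemma~\ref{l:local} for the $i$-th ball. Define
\[
\cT(g)=\sum_ib_i\,\om_\phi^{[n]}-\chi\rho_t .
\]

\smallskip
\emph{Step 3: $\cT$ is a continuous map from $\cK$ to $\cK$.}
The $b_i$ have disjoint supports. By Lemma~\ref{l:local}(ii) and the bound $\vep_i^{2n-2}\le Ch^2$, they satisfy $\|b_i\|_{C^0}+h^\alpha[b_i]_{C^{0,\alpha}}\leq C$. Hence
\[
\|\cT(g)\|_{C^0}+h^\alpha[\cT(g)]_{C^{0,\alpha}}\leq A_0,
\]
where $A_0$ does not depend on $A$, as long as $h$ is small enough for Lemma~\ref{l:local} to apply. Fix $A=A_0$.

By Lemma~\ref{l:local}(ii) and \eqref{e:ui}, as $h\to0$ we have, uniformly in $i$ and $g$,
\[
\int|b_i|\,\om_\phi^{[n]}\leq Ca_i^{n-1},\qquad \int b_i\,\om_\phi^{[n]}=(\lambda h\vep_i)^{2n-2}(\kappa+o(1))=a_i^{n-1}(\kappa+o(1)).
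\]
Each $b_i$ is supported within distance $Ch$ of $p_i$. So \eqref{e:weak} shows that $\cT(g)\rightharpoonup0$, uniformly in $g\in\cK$. The forms $\cT(g)$ are uniformly bounded and supported in $K'$, and the embedding $L^p(K')\to\cF$ is compact. Thus $\sup_{g\in\cK}\|\cT(g)\|_\cF\to0$. In particular, $\cT(\cK)\subset\cK$ for small $h$.

Fix such an $h$. The pair $(\phi,t)$ depends continuously on $g$, and so do the coordinates and the $\vep_i$. Each $u_i$ depends continuously on $g$ in $C^2$, hence in $C^4$ by \eqref{e:ui}. The last assertion of Lemma~\ref{l:local} shows that $\cT$ is continuous.

\smallskip
\emph{Step 4: conclusion.}
By Schauder's theorem, $\cT$ has a fixed point $g$. For this $g$, equation \eqref{e:g} reads $\Scal(\om_\phi)-c_t=\sum_ib_i$. So $\Scal(\tilde\om)=c_t$ by \eqref{e:tilde}. Lemma~\ref{l:reg}, applied in small balls or orbifold charts, shows that $\tilde\om$ is smooth.

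On an annulus of radius $r$ in an end, rescaled to unit size, $\phi$ is $O(r^{\delta-2})$ in $C^{2,\alpha}$. The rescaled difference $\Scal(\om_\phi)-\Scal(\om)$ is $O(r^2)$ in case (X) and $O(r^{-1})$ in case (Z), with all derivatives. Both are $O(r^{\delta-2})$, so Lemma~\ref{l:reg} gives the stated asymptotics.
\end{proof}

\begin{rmk}\label{r:uniform}
The construction of $\tilde\om$ used only Corollary~\ref{c:G}, the bound \eqref{e:chi}, and the positivity of $\rho_t$ on $K$. The number $h_0$ depends only on $\tau$, $C_0$, and the restrictions of $\om$, $r$, $\chi$, $\rho_t$ and the auxiliary metric to a neighbourhood of $K'$.
\end{rmk}

\subsection{Prescribing the tangent cones}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We prove the second statement first. Apply Proposition~\ref{p:main} in case (X), with a family of type (II). The resulting cscK metric $\tilde\om$ equals $\om_{Y_j}+dd^c\phi$ near $x_j$, and $\delta>2$. So it is conical at $x_j$ with the required tangent cone.

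By Lemma~\ref{l:local}(i), $\tilde\om$ is the curvature of a continuous Hermitian metric on the $\Q$-line bundle $\tilde L=\pi^*L-\sum a_iE_i$, smooth away from the $x_j$. By Lemma~\ref{l:interp}, this Hermitian metric can be changed near the $x_j$ into a smooth one with positive curvature on $\tilde X$. Hence $\tilde L$ is ample \cite{Gr}.

For the first statement, take a projective closure of $Y$ and resolve its singularities at infinity. This gives a normal polarized variety $(X,L)$ that is smooth away from the vertex, and the second statement applies to it. Replacing $\tilde L$ by a multiple scales the metric, which does not change the tangent cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $Y$ be the toric cone over $(\PP^1\times\PP^1,\cO(6,1))$, with moment polygon $P=[-3,3]\times[-\frac12,\frac12]$. Its toric Reeb fields correspond to positive affine functions $\ell$ on $P$. Up to universal factors, the volume and the total transversal scalar curvature of the link are
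\[
\mathbf V(\ell)=\int_P\ell^{-3}\,dx,\qquad\mathbf S(\ell)=\int_{\partial P}\ell^{-2}\,d\sigma,
\]
where $d\sigma$ is the lattice length. Legendre \cite{Le} proved that, when the moment cone has four facets, every critical ray of $\mathbf S^3/\mathbf V^2$ carries a toric Sasaki metric of constant scalar curvature. Since $\mathbf S>0$, each critical ray contains the Reeb field of a scalar-flat cone metric on $Y$.

For the flat cone $\C^3$ we have $\mathbf V=\frac12$ and $\mathbf S=3$. So the scalar-flat normalization is $\mathbf S=6\mathbf V$, and the volume density of the cone is then $2\mathbf V=\mathbf S^3/(108\mathbf V^2)$. The last expression is constant along rays. Take $\ell=1+bx_1/3$ with $|b|<1$, and put $y=1-b^2$. Then
\[
\mathbf V=\frac6{y^2},\qquad\mathbf S=\frac{10y+4}{y^2},\qquad\frac{\mathbf S^3}{108\mathbf V^2}=\frac{(5y+2)^3}{486\,y^2}.
\]
This function of $b$ is critical at $y=1$ and at $y=4/5$. The derivative in the remaining direction vanishes by the symmetry $x_2\mapsto-x_2$. We thus recover Legendre's two scalar-flat cone metrics on $Y$, and their volume densities are $343/486$ and $25/36$.

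Let $(X,L)$ be a compactification of $Y$ as in the previous proof. Set up case (X), with a family of type (I), for each of the two cone metrics. Choose one compact set $K$ containing the supports of both cut-off functions. Then choose one maximal $h$-separated subset of $K$, with $h$ below both thresholds. Proposition~\ref{p:main} gives two conical cscK metrics on the blow-up of $X$ at this set, one with each tangent cone.
\end{proof}

\subsection{Bubbling}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
\emph{Step 1: the bubble.}
If $\xi$ is regular, let $(\tilde Z,\om_{\tilde Z})$ be the scalar-flat manifold of Lemma~\ref{l:psc}. Otherwise, let it be the scalar-flat orbifold given by Proposition~\ref{p:main} in case (Z), with a family of type (I). In both cases $\tilde Z\to Y$ is a projective modification and, near infinity,
\[
\om_{\tilde Z}=\om_Y+dd^c\psi,\qquad|\nabla^k\psi|=O(r^{3/2-k}).
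\]

Let $(X,L)$ be a compactification of $Y$ as above. Set up case (X), with a family of type (I) as in Lemma~\ref{l:onto}. From now on $\delta\in(2,3)$ is the weight chosen for $X$. Let $\LL_{\tilde Z}$ be the operator \eqref{e:L} for $\om_{\tilde Z}$ and $c=0$. It has the same model on the cone as $\LL$, so \eqref{e:fred} holds for it with this weight.

We claim that $\LL_{\tilde Z}:W^{3,p}_\delta\to W^{-1,p}_{\delta-4}$ is onto. Let $u$ be a real function with $\LL_{\tilde Z}u=0$ and $u\in W^{4,p'}_{4-2n-\delta}$. Then $|\nabla^ku|=O(r^{4-2n-\delta-k})$. As $\om_{\tilde Z}$ is scalar-flat, $\LL_{\tilde Z}$ is a multiple of the Lichnerowicz operator. Integration by parts shows that $V=J\nabla u$ is real holomorphic.

Let $f$ be a homogeneous holomorphic function on $Y$. Each application of $V$ lowers its growth rate by at least $2$. So $V^kf=0$ for large $k$, by the maximum principle, and $f$ is a polynomial along each orbit of $V$. These orbits lie in level sets of $u$, which are compact where $u\neq0$. Hence $Vf=0$ on $\{u\neq0\}$. Such functions $f$ give local coordinates on a dense open set, so $du=0$ on $\{u\neq0\}$. Since $u$ tends to zero at infinity, $u=0$. This proves the claim.

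\smallskip
\emph{Step 2: gluing.}
For small $\vep$, replace $\{r<2\vep^{1/4}\}\subset X$ by $\{r<2\vep^{-3/4}\}\subset\tilde Z$, using the dilation by $\vep$. The result is a projective orbifold $X_\vep$. Cutting off the rescaled potential $\psi$ on $\{\vep^{1/4}\leq r\leq2\vep^{1/4}\}$ gives a K\"ahler metric $\om_\vep$. It equals $\om$ outside this annulus and $\vep^2\om_{\tilde Z}$ inside it.

Extend $r$ over the glued piece as $\vep$ times the weight function of $\tilde Z$. Define $\cE$, $\cF$ and $\cP_\vep$ on $X_\vep$ as before, using the same forms $\nu_a$ and the density
\[
\rho^\vep=(\Scal(\om_\vep)-c)\,\om_\vep^{[n]}.
\]
The geometry of $\om_\vep$ at scale $r$ is uniformly bounded, and so is $r^{\delta-2}$. Hence $\cP_\vep$ has uniformly bounded first and second derivatives on a ball of fixed radius.

We construct a uniformly bounded right inverse of $d\cP_\vep$ at $0$. Split $f\in\cF$ as $f_1+f_2$ by a cut-off function, with $f_1$ supported in $\{r\geq\vep^{1/2}\}$ and $f_2$ in $\{r\leq2\vep^{1/2}\}$. Let $(\phi_1,t)$ be the image of $f_1$ under the right inverse on $X$ from Lemma~\ref{l:onto}. Let $\phi_2$ be the image of $f_2$ under the rescaled right inverse on $\tilde Z$ from Step~1, whose norm does not depend on $\vep$. Choose logarithmic cut-off functions with
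\[
\beta_1=\begin{cases}0,&r\leq\vep^{3/4},\\1,&r\geq\vep^{1/2},\end{cases}\qquad
\beta_2=\begin{cases}1,&r\leq2\vep^{1/2},\\0,&r\geq\vep^{1/4},\end{cases}\qquad
|\nabla^k\beta_j|\leq\frac{C_kr^{-k}}{|\log\vep|}\quad(k\geq1).
\]
Then
\[
\|d\cP_\vep(\beta_1\phi_1+\beta_2\phi_2,t)-f\|_\cF=o(1)\,\|f\|_\cF .
\]
Indeed, there are three errors. The commutators with the $\beta_j$ have norm $O(1/|\log\vep|)$. On the support of $\beta_1$, the metric $\om_\vep$ is $o(1)$-close to $\om$ in all scale invariant norms. On the support of $\beta_2$, the term of \eqref{e:L} involving $c$ has relative size $O(r^2)=o(1)$. A Neumann series gives the right inverse. Thus Corollary~\ref{c:G} holds on $X_\vep$, with $\tau$ and $C_0$ independent of $\vep$.

\smallskip
\emph{Step 3: the cscK metrics.}
The scalar curvature of $\om_\vep$ vanishes inside the gluing annulus, and is $O(\vep^{3/8}r^{-2})$ on it. Choose $\chi$ on $X$, vanishing near $x$ and equal to $1$ outside a small set $\{r<r_0\}$. Then
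\[
\|(1-\chi)\rho^\vep\|_\cF\leq Cr_0^{4-\delta}+C\vep^{3/8-(\delta-2)/4}\leq Cr_0^{4-\delta}+C\vep^{1/8}.
\]
So \eqref{e:chi} holds for a fixed small $r_0$ and all small $\vep$. Near $K'$ the data do not depend on $\vep$. By Remark~\ref{r:uniform}, we can apply Proposition~\ref{p:main} with one $h$ and one set $\{q_i\}$ for all small $\vep$. We obtain metrics $\tilde\om_\vep$ of scalar curvature $c$ on the blow-up $\tilde X_\vep$ of $X_\vep$ at these points. Let $\tilde X$ be the blow-up of $X$ at the same points.

\smallskip
\emph{Step 4: convergence.}
Since $h$ is fixed, the $a_i$ stay in a compact subset of $(0,\infty)$. By construction, the $\tilde\om_\vep$ are uniformly positive and bounded in $C^{0,\alpha}$ on compact subsets of $\tilde X\setminus\{x\}$. By Lemma~\ref{l:reg}, they converge smoothly there to a cscK metric $\om_\infty$, along a sequence $\vep_k\to0$.

Outside $K'$ we have $\tilde\om_\vep=\om_\vep+dd^c\phi_\vep$ with $\|\phi_\vep\|_\cE\leq C_0\tau$. Hence, near $x$, $\om_\infty=\om_Y+dd^c\phi_\infty$ with $\phi_\infty\in W^{3,p}_\delta$. As in Step~4 of Proposition~\ref{p:main}, $\om_\infty$ is conical with tangent cone $(Y,\om_Y)$.

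In the same region, $\tilde\om_\vep$ is uniformly equivalent to $\om_\vep$. This gives the volume bound in (i). It also shows that $\{r\leq s\}$ has diameter at most $Cs$ for $s\geq\vep$, which together with the smooth convergence gives (ii). The estimate $|\tilde\om_\vep-\om_\vep|\leq Cr^{\delta-2}$, its $C^{0,\alpha}$ version and Lemma~\ref{l:reg} give (iii), with limit $(\tilde Z,\om_{\tilde Z})$ at scale $\vep_k$.

The diffeomorphism type of $\tilde X_\vep$ does not depend on $\vep$. If $\xi$ is regular, the dilations lift to the manifold $\tilde Z$, so $\tilde X_\vep$ is a fixed projective manifold. The class $[\tilde\om_\vep]$ is then an affine function of $\vep^2$ and the $a_i$, so it converges along a subsequence.
\end{proof}

We end with two families of examples.

\begin{cor}\label{c:examples}
\begin{enumerate}
\item[(i)] Let $(D,L_D)$ be a polarized manifold of positive dimension with an extremal K\"ahler metric in $2\pi c_1(L_D)$. For all large $k$, the cone over $(D\times\PP^k,L_D\boxtimes\cO(1))$ is a conical singularity of a polarized cscK variety, and a bubbling limit of cscK orbifolds. The cone metric is not Ricci-flat.
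\item[(ii)] There is a smooth projective threefold with a non-collapsed sequence of cscK metrics, of fixed scalar curvature and in convergent K\"ahler classes, whose Gromov--Hausdorff limit is a normal projective variety with a singularity that is neither rational nor Cohen--Macaulay. In particular, this singularity is not log terminal for any boundary.
\end{enumerate}
\end{cor}

\begin{proof}
(i) By \cite[Theorem~A]{ALP}, the cone carries a scalar-flat cone metric for all large $k$. So Theorems~\ref{thm:A} and~\ref{thm:C} apply. If the metric were Ricci-flat, the real first Chern class of the punctured cone would vanish. By the Gysin sequence this forces $c_1(D)=(k+1)c_1(L_D)$, which holds for at most one $k$.

(ii) Let $\Sigma$ be a curve of genus $g\geq1$, and let $A$ be a line bundle of degree $g$ on it. The product cscK metric on $D=\PP^1\times\Sigma$ in the class of $\cO(1)\boxtimes A$ has positive scalar curvature, since $2-(2g-2)/g>0$. So the cone over $D$ has a scalar-flat metric with regular Reeb field, and Theorem~\ref{thm:C} applies. Since $H^1(D,\cO_D)\neq0$, the vertex is neither rational nor Cohen--Macaulay. Log terminal singularities are rational, which gives the last assertion.
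\end{proof}

\end{document}
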